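\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\F}{\mathcal F}
\newcommand{\Tan}{\operatorname{Tan}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\re}{\operatorname{Re}}

\title[Integral surfaces that cannot be smoothed]{Frobenius-type obstructions and\\ integral surfaces that cannot be smoothed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

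\begin{abstract}
Below the $C^{1,1}$ threshold a surface can be tangent to a non-involutive distribution of the same dimension on a set of positive measure, but this set is always full of holes. We show that, when the rank of the distribution exceeds the dimension of the surface, obstructions to integrability can fail on the entire surface, and at every order of differentiability. For each $m\ge1$ we construct a polynomial distribution that has foliations by integral graphs of class $C^{m,\alpha}$ for all $\alpha<1$, and no integral graph of class $C^{m,1}$ over any open set. We also construct a Carnot group of step two containing an embedded horizontal disc of the same regularity, bounded by an algebraic loop, such that every Lipschitz horizontal surface that has the same boundary, or is uniformly close to the disc, is singular on a set of positive area. The proofs rest on a Nash--Kuiper iteration of higher order, which reaches the critical exponent.
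\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $V$ be a smooth distribution of planes on $\R^n$ and let $S$ be a $k$-dimensional submanifold of class $C^1$. The \emph{tangency set} of $S$ to $V$ is
\[
\tau(S,V):=\{p\in S:\Tan(S,p)\subseteq V(p)\},
\]
and $S$ is an \emph{integral manifold} if $\tau(S,V)=S$. When $V$ has rank $k$, the existence of integral manifolds is governed by Frobenius' theorem. Their regularity is not an issue, because they are automatically smooth.

Regularity does matter for tangency sets. If $V$ has rank $k$ and is nowhere involutive, then $\tau(S,V)$ is null whenever $S$ is of class $C^{1,1}$. By Alberti's Lusin theorem for gradients \cite{Alberti}, refined by Balogh \cite{Balogh} and by Alberti, Massaccesi and Merlo \cite{AMM}, it can have positive measure when $S$ is of class $C^{1,\alpha}$ for all $\alpha<1$. However, it has no points of super-density \cite{Delladio}, and the main theorems of \cite{AMM} quantify how irregular it must be in terms of fractional perimeters. Thus a rough surface escapes Frobenius' obstruction only on a set with many holes.

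\medskip

In most applications the rank of $V$ is larger than $k$. This is the setting of Cartan's theory of Pfaffian systems \cite{BCG}, which includes all systems of partial differential equations, and of horizontal submanifolds of Carnot--Carath\'eodory spaces \cite{Gromov,AMM0}. Commutators now give only the first obstruction: if a $1$-form $\theta$ annihilates $V$, then $d\theta$ vanishes on every integral manifold, even a Lipschitz one. The other obstructions are found by differentiating repeatedly, so their derivation requires more regularity. On the other hand, the only nonlinearities in the derivatives are Jacobians, which are weakly continuous. One might therefore expect positive answers to the following questions.
\begin{itemize}
\item[(a)] If an analytic distribution has an integral graph of class $C^1$, or of class $C^m$ for some large universal $m$, does it have a smooth one?
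\item[(b)] Can a horizontal surface of class $C^m$ in a Carnot group be approximated by smooth horizontal maps? If a smooth loop bounds such a surface, does it bound a smooth one?
\end{itemize}
We show that the answers are negative for every $m$, with a sharp threshold. We write
\[
C^{m,1^-}:=\bigcap_{0<\alpha<1}C^{m,\alpha}.
\]

\begin{theorem}\label{th:A}
For every $m\ge1$ and $k\ge2$ there are $n$ and a bracket-generating distribution $V$ on $\R^n=\R^k\times\R^{n-k}$, spanned by polynomial vector fields, with the following properties.
\begin{itemize}
\item[(i)] For every ball $B\subset\R^k$, the cylinder $B\times\R^{n-k}$ is foliated by integral graphs over $B$ of class $C^{m,1^-}$.
\item[(ii)] No graph of class $C^{m,1}$ over a non-empty open subset of $\R^k$ is integral.
\item[(iii)] Every graph $S$ of class $C^\infty$ satisfies $\mathcal H^k(\tau(S,V))=0$.
\end{itemize}
\end{theorem}

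For $m=1$ the threshold is that of \cite{Balogh,AMM}, but the tangency set has no holes. In analytic terms, the theorem gives a first-order polynomial system of PDEs that has solutions of class $C^m$ and has no solution of class $C^{m+1}$ on any open set.

The restriction to graphs is the usual independence condition of Cartan's theory. It is needed in Theorem \ref{th:A}, since our distributions have smooth integral manifolds that are not transverse to the fibres. The next result involves no such condition, and concerns all horizontal maps, immersed or not. Let $D$ be the open unit disc. For a map $\Phi$ defined on a surface, let $\Sing_m\Phi$ be the closed set of points that have no neighbourhood on which $\Phi$ is of class $C^{m,1}$. Distances and Sobolev norms are taken in exponential coordinates.

\begin{theorem}\label{th:B}
For every $m\ge1$ there are a Carnot group $G$ of step two, a horizontal embedding $\Sigma:\overline D\to G$ of class $C^{m,1^-}$ and a number $\varepsilon>0$ with the following properties.
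\begin{itemize}
\item[(i)] The coordinates of the loop $\vartheta\mapsto\Sigma(e^{i\vartheta})$ are trigonometric polynomials.
\item[(ii)] If $M$ is a compact oriented surface and $\Phi:M\to G$ is a Lipschitz horizontal map that spans this loop, then $\Sing_m\Phi$ has positive area.
\item[(iii)] If $\Phi:\overline D\to G$ is a Lipschitz horizontal map with $\sup|\Phi-\Sigma|\le\varepsilon$, then $\Sing_m\Phi$ has positive area.
\item[(iv)] $\Sigma$ is not a limit in $W^{1,1}$ of horizontal maps $\overline D\to G$ of class $C^{m,1}$.
\end{itemize}
\end{theorem}

In (ii), to \emph{span} the loop means that $\Phi=\Sigma\circ\iota$ on $\partial M$ for a Lipschitz map $\iota:\partial M\to\partial D$ of degree one.

Thus smooth, or piecewise smooth, horizontal maps into a Carnot group need not be dense among those of class $C^m$, either uniformly or in any Sobolev norm. This contrasts with contact manifolds of dimension at least five, where Gromov's approximation theorems apply \cite[\S3]{Gromov}. Moreover, the horizontal Plateau problem for an algebraic loop can have embedded competitors of class $C^m$, while no Lipschitz competitor is smooth outside a closed null set. Finally, the natural homomorphism from the smooth horizontal fundamental group of $G$ to its Lipschitz fundamental group, both introduced in \cite{DHLT}, is not injective.

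\medskip

The obstruction that appears at $C^{m,1}$ can be prescribed. Below, $J^\ell$ is the space of $\ell$-jets of maps $\R^2\to\R^d$. A \emph{lift} of a graph in $\R^2\times\R^d$ is a graph over the same domain, in a larger product, that projects onto it.

\begin{theorem}\label{th:C}
Let $m\ge1$ and let $E:J^\ell\to\R^p$ be smooth. There is a smooth distribution $V$ on some $\R^2\times\R^d\times\R^N$, polynomial if $E$ is, such that for every disc $B$ and every $\varphi\in C^\infty(\overline B;\R^d)$ the following hold.
\begin{itemize}
\item[(i)] The graph of $\varphi$ lifts to an integral graph of class $C^{m,1^-}$.
\item[(ii)] It lifts to an integral graph of class $C^{m,1}$ if and only if $E(j^\ell\varphi)=0$. In this case there is a smooth lift.
\end{itemize}
\end{theorem}

\medskip

\noindent\emph{Earlier work.} Equations with rough solutions and no smooth ones have been known since Nash \cite{Nash} and Kuiper \cite{Kuiper}. See also \cite{Kallen}, and \cite{LP,IL} for the Monge--Amp\`ere equation and system. Those solutions are at best of class $C^{1,\alpha}$. When the equations are written as Pfaffian systems, the gradient becomes a coordinate, and the corresponding surfaces are only H\"older continuous. The same is true of the horizontal maps built by Wenger and Young \cite{WYH} and by Schikorra \cite{Schikorra}. We know of no earlier example of this phenomenon for classical, that is $C^1$, integral manifolds of an analytic distribution.

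The closest predecessor of Theorem \ref{th:B} is due to Wenger and Young \cite{WY}. They showed that the smooth horizontal and the Lipschitz homotopy groups of Heisenberg groups can differ in higher degrees. Their Lipschitz fillings have rank smaller than the dimension of the domain, whereas $\Sigma$ is an embedding with arbitrarily many derivatives.

\subsection{Future directions}

Our distributions are built for the purpose, and their dimension is large, though polynomial in $m$. We do not know whether a generic distribution without smooth integral surfaces can have integral surfaces of class $C^1$. We also do not know whether Theorem \ref{th:A} has a version without the independence condition. Finally, it would be interesting to find, for surfaces between $C^{m,1}$ and $C^\infty$, a trade-off like that of \cite{AMM} between the surface and its tangency set. The question on currents with fractional boundary raised in \cite{AMM} concerns the first obstruction only, and we do not address it.

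\subsection*{Ideas of the proofs}

Take $m=1$. For an $h\times L$ matrix $u$ and an $L\times h$ matrix $v$, both functions of $(x,y)$, consider the \emph{transvectant}
\[
\B(u,v)=u_{xxx}v_{yyy}-3u_{xxy}v_{xyy}+3u_{xyy}v_{xxy}-u_{yyy}v_{xxx}.
\]
This matrix has rank at most $4L$. So if $h>4L$, the equation $\B(u,v)=I$ has no solution of class $C^{2,1}$. On the other hand, $\B(u,v)$ is a double divergence of Jacobians of $(Du,Dv)$. Hence, after adding potentials, the equation says that a surface having $Du$ and $Dv$ among its coordinates is integral for a distribution. The surface is of class $C^{1,\alpha}$ when $u$ and $v$ are of class $C^{2,\alpha}$. Such divergence structures were studied by Olver \cite{Olver}.

It remains to solve $\B(u,v)=I$ in $C^{2,1^-}$. We take two columns, $u=(\gamma(x)\mid-\gamma(y))$, where $U=\gamma'''$ is a fixed lacunary series. The equation becomes linear in the rows $v,w$ of the second unknown:
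\[
U(x)\,\partial_y^3v+U(y)\,\partial_x^3w=I .
\]
The left-hand side seems to have rank two. But $U$ oscillates through all directions at each of its frequencies, so a resonance between $U$ and $v$ can produce any matrix. This leaves an error at a higher frequency, to be cancelled at the next step. Lusin-type constructions push the error into the gaps of a Cantor set; here it is pushed to infinite frequency.

Two features of the iteration come from convex integration. One is the use of two blocks, each oscillating in its own direction, as in the theorem of Inauen and Lewicka \cite{IL} on the Monge--Amp\`ere system. The other is repeated integration by parts, as in Cao, Hirsch and Inauen \cite{CHI}.

For Theorem \ref{th:B} we replace $I$ by $(\re F''')I$, where $F$ is a complex coordinate that horizontality forces to be holomorphic. Every holomorphic $F$ then occurs on a rough surface, while only cubic polynomials occur on regular ones. To treat maps with many sheets we use the power sums of $F$ over the sheets, a classical device in the study of boundaries of holomorphic chains \cite{HL}.

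\section{Notation and preliminary results}

Throughout the paper $m\ge1$ is fixed, and
\[
r:=2m+1,\qquad L:=6(r+1),\qquad h:=L(r+1)+1 .
\]
We also use the following notation.
\begin{itemize}
\item $z=x+iy$ is the coordinate of $\R^2=\CC$.
\item $I$ is the $h\times h$ identity matrix.
\item $D^mu:=(\partial_x^{m-a}\partial_y^au)_{a=0}^m$.
\item $C$ is a constant that depends only on $m$ and may change from line to line. Further dependence is shown by a subscript.
\end{itemize}
Regularity classes on open sets are meant locally. Norms without a domain are taken on all of $\R^2$.

\subsection{Carnot groups of step two}\label{ss:groups}

Let $\Omega=(\Omega^1,\dots,\Omega^p)$ be linearly independent constant $2$-forms on $\R^d$. The product
\[
(X,t)(X',t'):=\bigl(X+X',\,t+t'+\tfrac12\Omega(X,X')\bigr)
\]
makes $\R^d\times\R^p$ a Carnot group of step two. Its horizontal distribution is the kernel of the left-invariant $\R^p$-valued form
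\[
\theta:=dt-\tfrac12\Omega(X,dX),\qquad\text{and}\qquad d\theta=-\Omega .
\]
A Lipschitz map $\Phi=(X,t)$ is \emph{horizontal} if $\Phi^*\theta=0$ almost everywhere. Taking the distributional exterior derivative gives $X^*\Omega=0$ almost everywhere.

Conversely, let $X$ be of class $C^{m,1^-}$ on a closed disc, with $X^*\Omega=0$. Then $\frac12\Omega(X,dX)$ is a closed form of class $C^{m-1,1^-}$. If $t$ is a primitive of it, then $(X,t)$ is horizontal and of class $C^{m,1^-}$.

\subsection{The transvectant and its divergence structure}

For matrix-valued functions $u,v$ whose product $uv$ is defined, set
\begin{equation}\label{eq:B}
\B(u,v):=\sum_{j=0}^r(-1)^j\binom rj\,
(\partial_x^{r-j}\partial_y^ju)\,(\partial_x^j\partial_y^{r-j}v).
\end{equation}
For tuples $\mathbf u=(u_0,\dots,u_m)$ and $\mathbf v=(v_0,\dots,v_m)$, define $N=(N_0,\dots,N_{2m})$ by
\[
N_l(\mathbf u,\mathbf v):=(-1)^{m+l}\sum_{a+b=l}\binom ma\binom mb
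\bigl(\partial_xu_a\,\partial_yv_b-\partial_yu_a\,\partial_xv_b\bigr).
\]
For $Y=(Y_0,\dots,Y_{2m})$ and $\psi=(\psi_0,\dots,\psi_{2m-1})$, set
\[
\PP Y:=\sum_{l=0}^{2m}\partial_x^l\partial_y^{2m-l}Y_l,\qquad
\K\psi:=(\partial_x\psi_l-\partial_y\psi_{l-1})_{l=0}^{2m},
\]
where $\psi_{-1}=\psi_{2m}=0$. A telescoping sum gives $\PP\K=0$.

\begin{proposition}\label{p:div}
If $u,v$ are of class $C^{2m,1}$, then in the sense of distributions
\begin{equation}\label{eq:div}
\B(u,v)=\PP N(D^mu,D^mv).
\end{equation}
\end{proposition}

\begin{proof}
Both sides are bilinear differential operators with constant coefficients. For smooth functions it is therefore enough to compare their symbols. Write $\xi\wedge\eta=\xi_1\eta_2-\xi_2\eta_1$ and $\zeta=\xi+\eta$. The symbol of $\B$ is $(\xi\wedge\eta)^r$. By the binomial formula, that of the right-hand side is
\[
(-1)^m(\xi\wedge\eta)(\xi\wedge\zeta)^m(\eta\wedge\zeta)^m=(\xi\wedge\eta)^{2m+1}.
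\]
The general case follows by mollification, which converges in $W^{r,2}_{\rm loc}$.
\end{proof}

For $u,v$ of class $C^{m+1}$ we take \eqref{eq:div} as the definition of $\B(u,v)$. The resulting operator is bilinear, local, and continuous from $C^{m+1}\times C^{m+1}$ to distributions. It commutes with translations and rotations, and satisfies
\begin{equation}\label{eq:scale}
\B\bigl(\ell^ru(\cdot/\ell),\ell^rv(\cdot/\ell)\bigr)=\B(u,v)(\cdot/\ell)\qquad(\ell>0).
\end{equation}
These invariances are read off the symbol for smooth functions, and extend by continuity.

The next statement is a Poincar\'e lemma for $\K$. For $m=1$ it is Saint-Venant's compatibility theorem.

\begin{proposition}\label{p:K}
Let $Y$ be of class $C^{m-1,1^-}$ on $\R^2$, with $\PP Y=0$. Then there is $\psi$ of class $C^{m,1^-}$ on $\R^2$ with $\K\psi=Y$. Moreover, $\psi$ is a polynomial on every connected open set on which $Y$ is a polynomial.
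\end{proposition}

\begin{proof}
The operator $\partial_x$ is surjective on distributions on $\R^2$. We can thus choose $\psi_0,\dots,\psi_{2m-1}$ in turn so that $\partial_x\psi_l=Y_l+\partial_y\psi_{l-1}$. Then $Y-\K\psi=(0,\dots,0,\varrho)$, and applying $\PP$ gives $\partial_x^{2m}\varrho=0$. Hence $\varrho=\sum_{j<2m}x^jc_j(y)$ for some distributions $c_j$ on $\R$.

Choose $\Psi=\sum_{j<2m}x^j\Psi_j(y)$ with $\Psi_j^{(2m)}=-c_j$, and add $\partial_x^{2m-1-l}\partial_y^l\Psi$ to each $\psi_l$. This adds $(0,\dots,0,\varrho)$ to $\K\psi$, so that now $\K\psi=Y$.

By ascending and descending induction on $l$,
\[
\partial_x^{l+1}\psi_l=\sum_{j\le l}\partial_x^j\partial_y^{l-j}Y_j,\qquad
\partial_y^{2m-l}\psi_l=-\sum_{j>l}\partial_x^{j-l-1}\partial_y^{2m-j}Y_j .
\]
If $a+b=2m$, then $a\ge l+1$ or $b\ge 2m-l$. So every derivative of order $2m$ of $\psi_l$ is a linear combination of derivatives of order $2m-1$ of $Y$. This proves the last assertion.

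In particular, $\Delta^m\psi_l$ is such a combination. By Schauder theory we can locally write $Y=\Delta^m\widetilde Y$ with $\widetilde Y$ of class $C^{3m-1,\alpha}$. Then $\psi_l$ differs from a combination of derivatives of order $2m-1$ of $\widetilde Y$ by a polyharmonic, hence smooth, function. Therefore $\psi_l$ is of class $C^{m,\alpha}$ for all $\alpha<1$.
\end{proof}

\subsection{A scale of Gevrey norms}

The following norms control all derivatives at once, so that the iteration needs no intermediate smoothing. For $\lambda\ge1$ and a smooth function $Z$ on $\R^2$, let
\[
[Z]_\lambda:=\sum_{\beta\in\mathbb N^2}\frac{\|\partial^\beta Z\|_\infty}{\lambda^{|\beta|}(\beta!)^2}.
\]
For matrices we take the maximum over the entries. The norm is non-increasing in $\lambda$, and
\begin{gather}
[ZZ']_\lambda\le[Z]_\lambda[Z']_\lambda,\qquad [e^{in\lambda x}]_\lambda\le e^{|n|},\label{eq:G1}\\
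[\partial^\kappa Z]_{2\lambda}\le C_\kappa\lambda^{|\kappa|}[Z]_\lambda,\qquad
\|Z\|_{C^{r-1,\alpha}}\le C\lambda^{r-1+\alpha}[Z]_\lambda .\label{eq:G2}
\end{gather}
The product estimate follows from Leibniz' rule. The first estimate in \eqref{eq:G2} holds because $2^{-|\beta|}((\beta+\kappa)!/\beta!)^2$ is bounded in $\beta$, and the second follows by interpolation.

We fix $\phi\in C_c^\infty(D)$ with $[\phi]_1<\infty$ such that $T*\phi=T$ for all polynomials $T$ of degree less than $r$. To obtain it, take a non-negative bump function of Gevrey order $3/2$ and multiply it by a polynomial chosen to adjust the moments.

\section{Functions with prescribed transvectant}

\subsection{The statements}

The goal of this section is the following result. Note that $L$ is too small for the right-hand side of \eqref{eq:B} to be invertible at any point.

\begin{theorem}\label{th:solve}
Let $B\subset\R^2$ be a disc and let $S\in W^{r,\infty}(\R^2;\R^{h\times h})$ vanish outside $B$. Let $P$ be a real scalar differential operator with constant coefficients, homogeneous of order $r$. Then there are
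\[
u:\R^2\to\R^{h\times L},\qquad v:\R^2\to\R^{L\times h}
\]
of class $C^{2m,1^-}$, vanishing outside $B$, such that $\B(u,v)=PS$.
\end{theorem}

We deduce it from a linear statement. Let
\[
\lambda_q:=4^{q^2}\quad(q\ge0),\qquad
\Gamma(s):=\sqrt2\,(\cos s,\cos2s,\dots,\cos hs)^{\mathsf T}.
\]
The entries of $\Gamma$ and of $\Gamma\Gamma^{\mathsf T}-I$ are trigonometric polynomials of degree at most $2h$ and mean zero. Let $\widetilde\Gamma$ be the periodic function of mean zero with $\widetilde\Gamma^{(r)}=\Gamma$, and put
\[
\gamma_q(s):=\sum_{j=1}^q\lambda_j^{-r}\widetilde\Gamma(\lambda_js),\qquad
U_q(s):=\gamma_q^{(r)}(s)=\sum_{j=1}^q\Gamma(\lambda_js).
\]
The $\gamma_q$ converge to a function $\gamma$ in the norm of $C^{r-1,\alpha}(\R)$, for every $\alpha<1$.

\begin{proposition}\label{p:core}
For every $S\in W^{r,\infty}(\R^2;\R^{h\times h})$ there are $v,w:\R^2\to\R^{1\times h}$, supported in the closed $1$-neighbourhood of $\supp S$, such that
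\[
\B(\gamma(x),v)-\B(\gamma(y),w)=\partial_x^rS
\]
and, for every $\alpha\in(0,1)$,
\[
\|v\|_{C^{r-1,\alpha}}+\|w\|_{C^{r-1,\alpha}}\le C_\alpha\|S\|_{W^{r,\infty}} .
\]
\end{proposition}

\subsection{The iteration}

\begin{proof}[Proof of Proposition \ref{p:core}]
We may assume that $\|S\|_{W^{r,\infty}}=1$.

\smallskip
\textsc{Decomposition of the datum.}
Let $\phi_q:=\lambda_q^2\phi(\lambda_q\,\cdot)$. Set $S_0:=S*\phi_0$ and $S_q:=S*(\phi_q-\phi_{q-1})$ for $q\ge1$. Convolution with $\phi_q-\phi_{q-1}$ annihilates polynomials of degree less than $r$. When computing $\partial^\beta S_q$ at a point, we may thus subtract from $S$ its Taylor polynomial of degree $r-1$ at that point. This gives
\[
\|\partial^\beta S_q\|_\infty\le C\lambda_{q-1}^{-r}\lambda_q^{|\beta|}\|\partial^\beta\phi\|_\infty ,
\]
with $C$ independent of $\beta$. Hence
\begin{equation}\label{eq:Sq}
[S_0]_{\lambda_0}\le C,\qquad [S_q]_{\lambda_q}\le C\lambda_{q-1}^{-r}\quad(q\ge1).
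\end{equation}

We shall construct smooth rows $v_q,w_q$ and smooth $h\times h$ matrices $A_q,B_q$, all supported in the closed $1$-neighbourhood of $\supp S$, such that
\begin{equation}\label{eq:ind}
U_q(x)\,\partial_y^rv_q+U_q(y)\,\partial_x^rw_q+\partial_y^rA_q+\partial_x^rB_q=\partial_x^r(S*\phi_q).
\end{equation}
The size of the errors $A_q,B_q$ is measured by
\[
b_q:=\max_{0\le j\le q}\lambda_j^r\bigl([A_j]_{\lambda_j}+[B_j]_{\lambda_j}\bigr).
\]

\smallskip
\textsc{Base step.} Take $v_0=w_0=0$, $A_0=0$ and $B_0=S_0$. Then \eqref{eq:ind} holds and $b_0\le C$.

\smallskip
\textsc{Inductive step.} Write $\lambda=\lambda_{q+1}$ and set
\begin{equation}\label{eq:update}
v_{q+1}:=v_q+\Gamma(\lambda x)^{\mathsf T}A_q,\qquad
w_{q+1}:=w_q+\Gamma(\lambda y)^{\mathsf T}B_q .
\end{equation}
Then $U_{q+1}(x)v_{q+1}=U_q(x)v_q+A_q+R$, where
\[
R:=\Gamma(\lambda x)v_q+U_q(x)\Gamma(\lambda x)^{\mathsf T}A_q+(\Gamma\Gamma^{\mathsf T}-I)(\lambda x)\,A_q .
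\]
Similarly $U_{q+1}(y)w_{q+1}=U_q(y)w_q+B_q+R'$, where $R'$ is given by the same formula with $y,w_q,B_q$ in place of $x,v_q,A_q$. So \eqref{eq:ind} holds at stage $q+1$ provided that
\begin{equation}\label{eq:need}
\partial_y^rA_{q+1}+\partial_x^rB_{q+1}=\partial_x^rS_{q+1}-\partial_y^rR-\partial_x^rR' .
\end{equation}
We now rewrite $\partial_y^rR$. The term $\partial_x^rR'$ is treated in the same way, with $x$ and $y$ exchanged.

Each entry of $R$ is a linear combination, with at most $C$ terms and coefficients at most $C$, of functions $e^{i\mu x}Z$. Here $\mu=n\lambda$ with $0<|n|\le2h$, and $Z$ is an entry of $A_q$, or such an entry multiplied by an entry of $U_q(x)$, or an entry of $v_q$. We claim that in all cases
\begin{equation}\label{eq:Z}
[\partial_y^rZ]_{2\lambda_q}+\lambda^{-r}[\partial_x^{2r}Z]_{2\lambda_q}\le C(q+1)b_q .
\end{equation}

In the first two cases \eqref{eq:G1} gives $[Z]_{\lambda_q}\le C(q+1)b_q\lambda_q^{-r}$, and \eqref{eq:Z} follows from \eqref{eq:G2}. In the third case we use
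\[
v_q=\sum_{j<q}\Gamma(\lambda_{j+1}x)^{\mathsf T}A_j .
\]
Derivatives in $y$ do not fall on the oscillating factors. Hence, for $j<q$,
\[
\bigl[\partial_y^r\bigl(\Gamma(\lambda_{j+1}x)^{\mathsf T}A_j\bigr)\bigr]_{2\lambda_q}
\le C[\partial_y^rA_j]_{2\lambda_j}\le Cb_q .
\]
For the derivatives in $x$ we have
\[
\bigl[\partial_x^{2r}\bigl(\Gamma(\lambda_{j+1}x)^{\mathsf T}A_j\bigr)\bigr]_{2\lambda_q}
\le C\lambda_{j+1}^{2r}\lambda_j^{-r}b_q\le C\lambda^rb_q,
\]
because $\lambda_{j+1}^2/\lambda_j=4^{j^2+4j+2}\le\lambda_{j+2}\le\lambda$. Summing over $j$ proves \eqref{eq:Z}.

The polynomials $(1+T)^r$ and $T^{2r}$ are coprime. Fix polynomials $\pi_1,\pi_2$ with
\[
1=(1+T)^r\pi_1(T)+T^{2r}\pi_2(T),
\]
and substitute $T=(i\mu)^{-1}\partial_x$. Since $\partial_x(e^{i\mu x}Z)=i\mu\,e^{i\mu x}(1+T)Z$, we obtain
\begin{equation}\label{eq:ibp}
\begin{split}
\partial_y^r(e^{i\mu x}Z)={}&\partial_x^r\Bigl((i\mu)^{-r}e^{i\mu x}\,\pi_1(T)\,\partial_y^rZ\Bigr)\\
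&+\partial_y^r\Bigl((i\mu)^{-2r}e^{i\mu x}\,\pi_2(T)\,\partial_x^{2r}Z\Bigr).
\end{split}
\end{equation}
We have $|\mu|\ge\lambda\ge4\lambda_q$. So \eqref{eq:G2} shows that $[\pi_j(T)Z']_\lambda\le C[Z']_{2\lambda_q}$ for every $Z'$ and $j=1,2$. By \eqref{eq:G1} and \eqref{eq:Z}, the two functions in large parentheses in \eqref{eq:ibp} have $[\,\cdot\,]_\lambda$-norm at most $C(q+1)b_q\lambda^{-r}$. They are supported in $\supp Z$.

Adding up these identities and taking real parts, we find $A_{q+1},B_{q+1}$ that satisfy \eqref{eq:need} and have the required support. With \eqref{eq:Sq} we get
\[
b_{q+1}\le C(q+1)b_q+C(\lambda_{q+1}/\lambda_q)^r=C(q+1)b_q+C\,4^{r(2q+1)} .
\]
By induction, $b_q\le C^{q+1}q!$ for a larger constant $C$.

\smallskip
\textsc{Convergence.} By \eqref{eq:update}, \eqref{eq:G1} and \eqref{eq:G2},
\[
\|v_{q+1}-v_q\|_{C^{r-1,\alpha}}\le Cb_q\lambda_q^{-r}\lambda_{q+1}^{r-1+\alpha}
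\le C^{q+1}q!\;4^{-(1-\alpha)q^2},
\]
and the same holds for $w_q$. The right-hand side is summable for each $\alpha<1$. Thus $v_q\to v$ and $w_q\to w$ in every $C^{r-1,\alpha}$, with the stated bounds. Moreover $A_q,B_q\to0$ and $S*\phi_q\to S$ uniformly.

Since $r$ is odd, the first two terms of \eqref{eq:ind} are $\B(\gamma_q(x),v_q)$ and $-\B(\gamma_q(y),w_q)$. Since $r-1\ge m+1$, the continuity of $\B$ on $C^{m+1}\times C^{m+1}$ allows us to pass to the limit in \eqref{eq:ind}.
\end{proof}

\subsection{Localization to a disc}

\begin{proof}[Proof of Theorem \ref{th:solve}]
By translation and scaling we may assume that $B=D$. The operator $P$ is a linear combination of the $r$-th derivatives in $r+1$ pairwise non-parallel directions. Placing the matrices $u$ side by side and stacking the matrices $v$ adds the transvectants. By rotation invariance, it is therefore enough to treat $P=\partial_x^r$, with $6$ in place of $L$.

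Let $\delta:=1-|z|$. Choose $\eta_n,\chi_n\in C_c^\infty(D)$ for $n\ge0$, with derivatives of order $j$ bounded by $C_j2^{nj}$, such that $\sum_n\eta_n=1$ on $D$ and
\begin{gather*}
\supp\eta_n\subset\{\tfrac12\le2^n\delta\le2\},\qquad
\supp\chi_n\subset\{\tfrac13\le2^n\delta\le\tfrac52\},\\
\chi_n=1\ \text{ near }\ \{\tfrac38\le2^n\delta\le\tfrac{17}8\}.
\end{gather*}
Since $S$ vanishes outside $D$, its derivatives of order $j\le r$ are $O(\delta^{r-j})$ in $D$. With $\ell_n:=2^{-n-3}$, the functions $\ell_n^{-r}(\eta_nS)(\ell_n\,\cdot)$ are thus bounded in $W^{r,\infty}$, uniformly in $n$. Let $\hat v_n,\hat w_n$ be given by Proposition \ref{p:core} for these data, and set
\[
u^n:=\ell_n^r\,\chi_n\,\bigl(\gamma(x/\ell_n)\mid-\gamma(y/\ell_n)\bigr),\qquad
v^n:=\ell_n^r\begin{pmatrix}\hat v_n(\cdot/\ell_n)\\ \hat w_n(\cdot/\ell_n)\end{pmatrix}.
\]
The support of $v^n$ lies within distance $\ell_n$ of $\supp\eta_n$, so $\chi_n=1$ near it. By locality and \eqref{eq:scale},
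\[
\B(u^n,v^n)=\partial_x^r(\eta_nS),\qquad
\|u^n\|_{C^{r-1,\alpha}}+\|v^n\|_{C^{r-1,\alpha}}\le C_{\alpha,S}\,\ell_n^{1-\alpha}.
\]

For $c=0,1,2$, let $u^{(c)}$ and $v^{(c)}$ be the sums of $u^n$ and $v^n$ over $n\equiv c\pmod3$. The sums converge in every $C^{r-1,\alpha}$ and vanish outside $D$. The supports of $\chi_n$ and $\chi_{n'}$ are disjoint when $|n-n'|\ge3$, so there are no cross terms, and
\[
\sum_{c=0}^2\B(u^{(c)},v^{(c)})=\sum_n\partial_x^r(\eta_nS)=\partial_x^rS .
\]
Each $u^{(c)}$ has two columns, which gives six in total.
\end{proof}

\section{Integral surfaces below and at the threshold}

\subsection{From horizontal graphs to the transvectant equation}

\begin{definition}
Let $G_0$ be the following Carnot group of step two. The coordinates of its first layer are $x,y,f\in\R$ and the entries of
\[
u_0,\dots,u_m\in\R^{h\times L},\quad v_0,\dots,v_m\in\R^{L\times h},\quad
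\psi_0,\dots,\psi_{2m-1}\in\R^{h\times h}.
\]
Its $2$-forms are the entries of
\begin{equation}\label{eq:f1}
du_a\wedge dx+du_{a+1}\wedge dy,\qquad dv_a\wedge dx+dv_{a+1}\wedge dy
\end{equation}
for $0\le a<m$, and the entries of
\begin{equation}\label{eq:f2}
\begin{split}
&(-1)^{m+l}\sum_{a+b=l}\binom ma\binom mb\,du_a\wedge dv_b\\
&\qquad\qquad-d\psi_l\wedge dy-d\psi_{l-1}\wedge dx-\delta_{l,2m}\,I\,df\wedge dy
\end{split}
\end{equation}
for $0\le l\le2m$. As before, $\psi_{-1}=\psi_{2m}=0$.
\end{definition}

These forms are linearly independent. Indeed, in a vanishing combination the monomials $du\wedge dv$ force the coefficients of \eqref{eq:f2} to vanish. The monomials containing $dx$ then do the same for \eqref{eq:f1}.

By a \emph{graph} in $G_0$ we mean a graph over the coordinates $(x,y)$. Write $\F f:=(0,\dots,0,\partial_xf\,I)$, so that $\PP\F f=\partial_x^rf\,I$. The forms \eqref{eq:f1} and \eqref{eq:f2} vanish on a $C^1$ graph exactly when
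\begin{equation}\label{eq:sys}
\partial_yu_a=\partial_xu_{a+1},\qquad \partial_yv_a=\partial_xv_{a+1},\qquad
N(\mathbf u,\mathbf v)-\K\psi=\F f .
\end{equation}

\begin{proposition}[Rigidity]\label{p:rigid}
Every horizontal graph of class $C^{m,1}$ in $G_0$ satisfies $\partial_x^rf=0$ in the sense of distributions.
\end{proposition}

\begin{proof}
We may work on a disc. The first two equations in \eqref{eq:sys} and $m$ applications of the Poincar\'e lemma give $u,v$ of class $C^{2m,1}$ with $\mathbf u=D^mu$ and $\mathbf v=D^mv$. Apply $\PP$ to the third equation. By Proposition \ref{p:div},
\[
\partial_x^rf\,I=\B(u,v),
\]
where the right-hand side is the locally bounded function \eqref{eq:B}. At almost every point it is a sum of $r+1$ matrices of rank at most $L$, so it has rank less than $h$. A singular multiple of $I$ is zero.
\end{proof}

\begin{proposition}[Flexibility]\label{p:flex}
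Let $B$ be a disc. Every $f\in C^\infty(\overline B)$ is the $f$-coordinate of a horizontal graph in $G_0$ over $\overline B$ of class $C^{m,1^-}$. If $B=D$ and $f=\re z^{2r}$, the graph can be chosen so that its first-layer coordinates agree with polynomials on $\partial D$.
\end{proposition}

\begin{proof}
By \S\ref{ss:groups} it is enough to solve \eqref{eq:sys} in $C^{m,1^-}$. Extend $f$ to a smooth function with compact support. Theorem \ref{th:solve}, applied in a larger disc, gives $u,v$ of class $C^{2m,1^-}$ with $\B(u,v)=\partial_x^rf\,I$. Set $\mathbf u:=D^mu$ and $\mathbf v:=D^mv$. Then $N(\mathbf u,\mathbf v)-\F f$ is of class $C^{m-1,1^-}$ and is annihilated by $\PP$. Proposition \ref{p:K} provides $\psi$.

Now let $f=\re z^{2r}$ and $\rho:=1-z\bar z$. Since $\partial_{\bar z}^r\rho^r=-r!\,z^r$, the real operator
\[
P:=-\frac{(2r)!}{(r!)^2}\,\re\partial_{\bar z}^r
\qquad\text{satisfies}\qquad P\rho^r=\partial_x^rf\quad\text{on }\R^2 .
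\]
Write $P=\PP Q$, where $Q=(Q_0,\dots,Q_{2m})$ consists of first-order operators with constant coefficients. Apply Theorem \ref{th:solve} in $D$ to $P$ and $S:=\max\{\rho,0\}^rI$, and define $\mathbf u,\mathbf v$ as before. Both
\[
Y^1:=N(\mathbf u,\mathbf v)-QS\qquad\text{and}\qquad Y^2:=Q(\rho^rI)-\F f
\]
are of class $C^{m-1,1^-}$ and are annihilated by $\PP$. Let $\psi^1,\psi^2$ be given by Proposition \ref{p:K}. Then $\psi:=\psi^1+\psi^2$ solves \eqref{eq:sys} on $\overline D$.

Since $Y^2$ is a polynomial, so is $\psi^2$. Since $Y^1$ vanishes outside $\overline D$, the function $\psi^1$ agrees with a polynomial there, and by continuity also on $\partial D$. Finally, $\mathbf u$ and $\mathbf v$ vanish on $\partial D$.
\end{proof}

\subsection{Distributions without smooth integral graphs}

\begin{proof}[Proof of Theorem \ref{th:A}]
Let first $k=2$. Identify the hypersurface $\{f=x^r\}$ of $G_0$ with $\R^n$ by omitting the coordinate $f$, and let $V$ be the kernel of the restriction of $\theta$. It is spanned by polynomial vector fields. The substitution $f=x^r$ only turns $df\wedge dy$ into a multiple of $dx\wedge dy$. Hence the forms \eqref{eq:f1} and \eqref{eq:f2} remain linearly independent at each point, and $V$ is bracket-generating.

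Proposition \ref{p:flex} with $f=x^r$ gives an integral graph $\Sigma_0$ over $B$ of class $C^{m,1^-}$. Left translations by the subgroup $H:=\{x=y=f=0\}$ preserve the hypersurface and $V$, and act simply transitively on each fibre of $(x,y)$. Thus $(z,g)\mapsto g\,\Sigma_0(z)$ is a $C^{m,1^-}$ diffeomorphism from $B\times H$ onto $B\times\R^{n-2}$. This proves (i). Item (ii) follows from Proposition \ref{p:rigid}, because $\partial_x^rx^r=r!$.

For (iii), suppose that a smooth graph $\Phi$ has a tangency set of positive measure. The coefficients of $\Phi^*\theta$ are smooth and vanish on this set, so they vanish to infinite order at any of its density points. The Taylor series of $\Phi$ at such a point solves \eqref{eq:sys} as a formal power series. The Poincar\'e lemma and \eqref{eq:div} hold for formal series, so we obtain formal series $u,v$ with $\B(u,v)=r!\,I$. But the constant term on the left has rank less than $h$, a contradiction.

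For $k>2$, take the product of $V$ with the tangent bundle of $\R^{k-2}$, and count the new coordinates among those of the base. Products of the graphs above with $\R^{k-2}$ give (i). Freezing the new coordinates reduces (ii) to the case $k=2$. By Fubini's theorem the same holds for (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:C}]
Start from $J^\ell$ with its contact forms. For each component $E_\nu$ of $E$, add a copy of the coordinates of $G_0$ other than $x,y$, together with the corresponding forms $\theta$. For each $\nu$, add also coordinates $f_1,\dots,f_{r-1}$ and $e_0,\dots,e_{r-1}$, and the forms
\[
df_j-f_{j+1}\,dx-e_j\,dy\qquad(0\le j<r),
\]
where $f_0:=f$ and $f_r:=E_\nu$. The resulting system can be solved for the differentials of the jet coordinates of order less than $\ell$, of the $f_j$ with $j<r$, and of the $t$. Its kernel $V$ is therefore a smooth distribution, polynomial if $E$ is.

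On an integral graph that lifts $\varphi$, the jet coordinates are the derivatives of $\varphi$, and $\partial_x^rf=E_\nu(j^\ell\varphi)$ in the $\nu$-th copy. If the graph is of class $C^{m,1}$, Proposition \ref{p:rigid} gives $E(j^\ell\varphi)=0$. Conversely, if $E(j^\ell\varphi)=0$, we get a smooth lift by setting all the coordinates added to $J^\ell$ equal to zero.

For arbitrary $\varphi$, choose in each copy a smooth $f$ with $\partial_x^rf=E_\nu(j^\ell\varphi)$. Put $f_j=\partial_x^jf$ and $e_j=\partial_yf_j$, and apply Proposition \ref{p:flex}.
\end{proof}

\subsection{A horizontal disc that cannot be smoothed}

Let $G$ be the Carnot group obtained from $G_0$ by adding one coordinate $g$ to the first layer, and two $2$-forms: the real and imaginary parts of
\[
dz\wedge dF,\qquad\text{where }F:=f+ig .
\]
The forms remain linearly independent. The new ones vanish on a graph exactly when $F$ is a holomorphic function of $z$.

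Horizontal maps into $G$ project to horizontal maps into $G_0$. By Proposition \ref{p:rigid}, a horizontal graph of class $C^{m,1}$ in $G$ has $\re F^{(r)}=\partial_x^rf=0$, so $F^{(r)}$ is locally constant. Therefore
\begin{equation}\label{eq:poly}
\begin{gathered}
\text{on a horizontal graph of class $C^{m,1}$ over a disc,}\\
\text{$F$ is a polynomial in $z$ of degree at most $r$.}
\end{gathered}
\end{equation}

We now extend this to maps that are not graphs. Let $M$ be a compact oriented surface and let $\Phi:M\to G$ be Lipschitz and horizontal. Put $Z:=z\circ\Phi$ and $W:=F\circ\Phi$. By the area formula, for almost every $a\in\CC$ the set $Z^{-1}(a)$ is finite, and the Jacobian $JZ$ exists and is non-zero on it. For such $a$ and $j\ge0$, define
\[
\sigma_j(a):=\sum_{p\in Z^{-1}(a)}\sgn JZ(p)\;W(p)^j .
\]

\begin{proposition}\label{p:sums}
Let $B\subset\CC$ be an open disc disjoint from $Z(\partial M)$.
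\begin{itemize}
\item[(i)] For every $j\ge0$ and almost every $a\in B$,
\[
\sigma_j(a)=\frac1{2\pi i}\int_{\partial M}\frac{W^j\,dZ}{Z-a}.
\]
\item[(ii)] Suppose that $B\not\subset Z(\Sing_m\Phi)$. Then there are finitely many distinct polynomials $F_\nu$ of degree at most $r$, possibly none, and non-zero integers $n_\nu$, such that $\sigma_j=\sum_\nu n_\nu F_\nu^{\,j}$ almost everywhere on $B$, for every $j\ge0$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\chi\in C_c^\infty(B)$ and $\kappa(z):=\frac1\pi\int\frac{\chi(a)}{z-a}\,d\mathcal L^2(a)$. Then $\kappa$ is smooth and $\partial_{\bar z}\kappa=\chi$. Horizontality gives $dW\wedge dZ=0$ almost everywhere. By Stokes' theorem for Lipschitz maps and the area formula,
\[
\int_{\partial M}\kappa(Z)W^j\,dZ=\int_M\chi(Z)W^j\,d\bar Z\wedge dZ=2i\int\chi\,\sigma_j\,d\mathcal L^2 .
\]
Fubini's theorem now yields (i). In particular, $\sigma_j$ agrees almost everywhere on $B$ with a holomorphic function.

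Under the assumption of (ii), the set $B\setminus Z(\Sing_m\Phi)$ is open and non-empty. On its preimage, $\Phi$ is of class $C^{m,1}$. By Sard's theorem this set contains a regular value $a_0$ of $Z$. Since $M$ is compact, the preimage of a small disc $B_0$ around $a_0$ consists of finitely many sheets, each mapped onto $B_0$ by a diffeomorphism of class $C^{m,1}$.

On each sheet, $\Phi\circ Z^{-1}$ is a horizontal graph of class $C^{m,1}$. By \eqref{eq:poly}, $W\circ Z^{-1}$ is a polynomial of degree at most $r$. Collecting equal polynomials, we obtain the formula in (ii) on $B_0$. It extends to $B$ by analytic continuation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:B}]
Take the graph over $\overline D$ given by the second part of Proposition \ref{p:flex}, and set $F:=z^{2r}$. By \S\ref{ss:groups} this defines a horizontal graph $\Sigma:\overline D\to G$ of class $C^{m,1^-}$. Being a graph, it is an embedding.

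\smallskip
(i) Along $\partial D$ the first-layer coordinates are trigonometric polynomials. By horizontality, so are the derivatives of the second-layer coordinates. These coordinates are periodic, so they are trigonometric polynomials too.

\smallskip
In (ii) and (iii) we argue by contradiction and assume that $\Sing_m\Phi$ has zero area. Since $Z$ is Lipschitz, $Z(\Sing_m\Phi)$ is then null, and Proposition \ref{p:sums}(ii) applies. Let $B:=\frac12D$.

\smallskip
(ii) If $\Phi$ spans the loop, Proposition \ref{p:sums}(i) and Cauchy's formula give $\sigma_1(a)=a^{2r}$ on $B$. But $\sigma_1$ is a polynomial of degree at most $r$, a contradiction.

\smallskip
(iii) Fix $\varepsilon<4^{-r}/(2r+1)$. If $\sup|\Phi-\Sigma|\le\varepsilon$, then $Z|_{\partial D}$ avoids $B$ and winds once around it. Hence $\sigma_0=1$ on $B$, and at least one polynomial $F_1$ occurs in Proposition \ref{p:sums}(ii).

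For almost every $a\in B$ the values $F_\nu(a)$ are distinct, and the two finitely supported measures
\[
\sum_\nu n_\nu\,\delta_{F_\nu(a)}\qquad\text{and}\qquad
\sum_{p\in Z^{-1}(a)}\sgn JZ(p)\;\delta_{W(p)}
\]
have the same integral against every complex polynomial. By Lagrange interpolation they are equal. So $F_1(a)=W(p)$ for some $p\in\overline D$ with $Z(p)=a$. Since $|p-a|\le\varepsilon$,
\[
|F_1(a)-a^{2r}|\le|W(p)-p^{2r}|+|p^{2r}-a^{2r}|\le(2r+1)\varepsilon .
\]
By continuity this holds on $\overline B$. Since $F_1$ has degree at most $r$, Cauchy's estimate for the coefficient of $a^{2r}$ gives $4^{-r}\le(2r+1)\varepsilon$, a contradiction.

\smallskip
(iv) Suppose that horizontal maps $\Phi_n$ of class $C^{m,1}$ converge to $\Sigma$ in $W^{1,1}$. By Fubini's theorem, a subsequence converges in $W^{1,1}$, hence uniformly, on the boundary of some disc $M=\{|z|\le s\}$ with $\frac34<s<1$. For large $n$ in this subsequence, Proposition \ref{p:sums} shows that
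\[
a\longmapsto\frac1{2\pi i}\int_{\partial M}\frac{W_n\,dZ_n}{Z_n-a}
\]
is a polynomial of degree at most $r$ on $B$. These functions converge uniformly on $B$ to $a^{2r}$, which is impossible.
\end{proof}

\end{document}
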